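\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newcommand{\qed}{\hfill{\vrule width8pt height8pt}\medskip}
\newcommand{\proof}{\noindent\textbf{Proof\quad}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{thm}{Theorem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{EXISTENCE OF OPTIMAL CONTROLS FOR INCOMPRESSIBLE\\
IDEAL FLUID FLOW: THE DINI THRESHOLD}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

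\begin{abstract}
In this paper we ask when the optimal control problem for an incompressible
ideal fluid has a solution. We work in a three-dimensional periodic box and
measure the distance from a smooth target configuration to the identity in
$C^{1,m}$, where $m$ is a modulus of continuity. We show that all
sufficiently close targets admit an optimal control if and only if $m$
satisfies the Dini condition. In particular, there are smooth targets
arbitrarily $C^1$-close to the identity for which the least action is not
attained. In the Besov spaces $B^1_{\infty,q}$ local solvability holds
exactly when $q=1$. Both directions use a formula for the excess of action
that follows from the costate equation. The counterexamples come from an
auxiliary control problem, in which vorticity placed at successively smaller
scales steers the deformation history of one particle while the final
configuration stays nearly fixed.
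\end{abstract}

\section{Introduction}
In this paper we study the existence of optimal controls for an
incompressible ideal fluid. Bloch, Crouch, Holm and Marsden [2000] regarded
the velocity as a control which carries the fluid between two prescribed
configurations with least kinetic energy. They identified the extremals of
the maximum principle with the impulse form of the Euler equations (see
Holm [2009] and Gay-Balmaz and Ratiu [2011] for later developments). An
extremal is only a candidate for optimality. Our aim is to determine exactly
how close the two configurations must be to guarantee that an optimal control
exists.

This is the shortest path problem of Arnold [1966], and two classical results
bracket the answer in three dimensions. By Ebin and Marsden [1970], a target
close to the identity in $H^s$, $s>5/2$, or in a H\"older space
$C^{1,\alpha}$, is the end point of a short geodesic. Such a geodesic is
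optimal by the pressure criterion of Brenier [1989]; see Drivas, Heslin and
Misio{\l}ek [2026] for a recent treatment in $H^s$. On the other hand,
Shnirelman [1985] found smooth targets in the cube that admit no shortest
path. This led to the theory of generalized flows (Brenier [1989, 1999],
Ambrosio and Figalli [2009]). Shnirelman's targets twist the fluid strongly.
Shrinking the twisted region makes the displacement small but does not reduce
its derivative. To our knowledge it was not known whether nonexistence can
occur when the derivative is uniformly small.

We now state the problem. By right invariance and a change of time scale, we
may start from the identity and work on the interval $[0,1]$. Let
$\T^d=\R^d/\Z^d$.

\begin{dfn}
A \emph{motion} is a continuous map $(t,X)\mapsto\psi_t(X)$ from
$[0,1]\times\T^d$ to $\T^d$ such that $\psi_0=\id$, each $\psi_t$ is a volume
preserving homeomorphism, almost every particle path is absolutely
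continuous, and
\[
\A(\psi)=\frac12\int_0^1\!\!\int_{\T^d}|\dot\psi_t|^2\,dX\,dt<\infty .
\]
A \emph{target} is a smooth volume preserving diffeomorphism $h$ of $\T^d$
with $h-\id$ periodic. The optimal control problem is to minimize $\A$ among
motions with $\psi_1=h$.
\end{dfn}

Smooth motions are the flows of smooth divergence free controls $v$, and for
them $\A$ is the cost $\frac12\int\langle v,v\rangle\,dt$ of Bloch, Crouch,
Holm and Marsden [2000].

A \emph{modulus} is a continuous, concave, nondecreasing function $m$ on
$[0,\infty)$ which vanishes only at $0$. For periodic $f$ we put
\[
\|f\|_m=\|f\|_{C^1}+\sup_{X\ne X'}\frac{|Df(X)-Df(X')|}{m(|X-X'|)} .
\]

\begin{thm}\label{main}
Let $d=3$ and let $m$ be a modulus.

{\rm(a)} Suppose that $\int_0^1m(r)\,dr/r<\infty$. Then there is $\epsilon>0$
such that every target with $\|h-\id\|_m<\epsilon$ has exactly one minimizing
motion. This motion is a smooth extremal.

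{\rm(b)} Suppose that $\int_0^1m(r)\,dr/r=\infty$. Then for every
$\epsilon>0$ there is a target with $\|h-\id\|_m<\epsilon$ for which $\A$ has
no minimizer, either among all motions or among smooth motions. The target
may be taken to be the end point of a smooth extremal.
\end{thm}

\begin{cor}\label{besov}
Every target close enough to the identity in $B^1_{\infty,1}(\T^3)$ has a
unique minimizer. For each $q>1$ there are targets without a minimizer which
are arbitrarily close to the identity in $C^1\cap B^1_{\infty,q}$.
\end{cor}

Part (b) is the main result. Several earlier ideas enter its proof. The
reduction to a planar problem is Shnirelman's. The accumulation of strain over
many scales is familiar from Bahouri and Chemin [1994], Kiselev and
\v{S}ver\'ak [2014], and the ill-posedness results of Bourgain and Li [2015]
and Elgindi and Masmoudi [2020]. Here we must prescribe the entire time
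history of that strain, and do so without disturbing the end point. Part (a)
is a two-point counterpart of the existence theorem of Pak and Park [2004].
It uses the Cauchy invariants as in Zheligovsky and Frisch [2014].

In \S\ref{exsec} we derive the excess formula, and in \S\ref{dinisec} we
prove (a). In \S\ref{redsec} we reduce (b) to a statement about planar flows,
which is proved in \S\ref{ctrlsec} and \S\ref{scalesec}.

\section{Impulse and the Excess of Action}\label{exsec}
In this section we compare the action of an extremal with that of any other
motion. The extremal equations, with costate $\pi$, are
\begin{equation}\label{ext}
\dot\pi=-(Dv\circ\phi)^T\pi,\quad \dot\phi=v\circ\phi,\quad
v=\pi\circ\phi^{-1}-\nabla k,\quad \dv v=0 .
\end{equation}
The first two say that $(D\phi)^T\pi$ does not depend on time. Let $\PP$ be
the Hodge projection onto periodic divergence free fields, constants
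included. A smooth motion $\phi$ is thus an extremal if and only if it
satisfies Weber's formula
\begin{equation}\label{weber}
\PP\big((D\phi_t)^T\dot\phi_t\big)=v_0
\end{equation}
with $v_0$ independent of $t$. In that case $v$ solves the Euler equations
with initial value $v_0$, and we may take $\pi=(D\phi)^{-T}v_0$. We write
$\omega_0=\curl v_0$. Motions are always lifted to $\R^d$ starting from the
identity.

\begin{lemma}\label{excess}
Let $\phi$ be a smooth extremal, and let $\psi$ be a motion whose lift ends at
$\phi_1$. Put $y_t=\phi_t^{-1}\circ\psi_t$, so that each path
$t\mapsto y_t(X)$ is a closed loop in $\R^d$. Then
\begin{equation}\label{exc}
\A(\psi)-\A(\phi)=\int_{\T^d}\Big(\frac12\int_0^1|D\phi_t(y_t)\dot y_t|^2dt
+\oint v_0(y)\cdot dy\Big)dX .
\end{equation}
\end{lemma}

\proof We square the identity
$\dot\psi_t=\dot\phi_t(y_t)+D\phi_t(y_t)\dot y_t$ and integrate. Since $y_t$
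preserves volume, the first square gives $\A(\phi)$. By (\ref{weber}) the cross
term is $(v_0+\nabla f_t)(y_t)\cdot\dot y_t$ for a smooth periodic function
$f$. The gradient contributes nothing, because
\[
\int\nabla f_t(y_t)\cdot\dot y_t\,dX
=\frac{d}{dt}\int f_t(y_t)\,dX-\int(\partial_tf_t)(y_t)\,dX=0 .
\]
\qed

Two elementary remarks will be used with this lemma. First, a loop of length
$L$ bounds a cone of area at most $L^2/4$. By Stokes' theorem, any smooth
field $a$ on $\R^d$ therefore satisfies
\begin{equation}\label{loop}
\Big|\oint a\cdot dy\Big|\le\tfrac14L^2\sup|\curl a| .
\end{equation}
Second, if $\psi_1=\phi_1$ on the torus, then the lifts differ by a constant
$\nu\in\Z^d$. If $\nu\ne0$ and $\|\phi_1-\id\|_\infty\le\frac12$, then each
particle of $\psi$ travels a distance at least $\frac12$, so that
$\A(\psi)\ge\frac18$. The extremals we compare with below have
$\|\phi_1-\id\|_\infty\le\frac12$ and $\A(\phi)<\frac18$. Hence we need only
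consider $\nu=0$.

\section{Optimal Controls for Dini Targets}\label{dinisec}
In this section we prove Theorem \ref{main}(a). Let $\Delta_j$, $j\ge0$, be
the Littlewood--Paley blocks on $\T^3$ (see Bahouri, Chemin and Danchin
[2011]). The norm of $B^s_{\infty,q}$ is the $\ell^q$ norm of the sequence
$2^{js}\|\Delta_jf\|_\infty$. We write $Y=B^0_{\infty,1}$ and
$Z=B^1_{\infty,1}\subset C^1$. The $Z$ norm of a vector field $u$ is
equivalent to $|\int u|+\|\dv u\|_Y+\|\curl u\|_Y$. Since
$m(\lambda r)\le(1+\lambda)m(r)$, we have
\begin{equation}\label{lp}
2^j\|\Delta_jf\|_\infty\le Cm(2^{-j})\|f\|_m\qquad(j\ge1).
\end{equation}
The Dini condition thus gives $\|f\|_Z\le C\|f\|_m$, and (a) follows from the
next result.

\begin{thm}\label{pos}
If $h$ is a target and $\|h-\id\|_Z$ is small enough, then $h$ is the end
point of a smooth extremal which is the unique minimizing motion.
\end{thm}

\proof We first recall the estimate
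\begin{equation}\label{prod}
\|w\cdot\nabla a\|_Y\le C\|w\|_Y\|a\|_Z\qquad\mbox{when }\dv w=0 .
\end{equation}
It follows by summation from the fact that $\Delta_jw\cdot\nabla\Delta_la$ has
$Y$ norm at most $C2^l\|\Delta_jw\|_\infty\|\Delta_la\|_\infty$. If $|j-l|$ is
large, this holds because the spectrum of the product meets a bounded number
of blocks. Otherwise the product equals $\dv(\Delta_jw\,\Delta_la)$, whose
spectrum lies in a ball of radius $C2^l$, and we sum a geometric series.

By (\ref{prod}), the expressions $\nabla a\times\nabla b$ and
$(\nabla a\times\nabla b)\cdot\nabla c$ are bounded multilinear maps from $Z$
to $Y$. Write $\det(I+D\xi)=1+\dv\xi+Q(\xi)$, where $Q(\xi)$ is a sum of
minors and has mean zero. Set
\[
G(\xi)=-\nabla\Delta^{-1}Q(\xi),\qquad B(\xi,\eta)=\PP\big((D\xi)^T\eta\big).
\]
We have $\curl B(\xi,\eta)=\sum_i\nabla\eta_i\times\nabla\xi_i$. Hence $B$ is
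a bounded bilinear map on $Z$, and $G$ is a bounded polynomial on $Z$ with
terms of degrees two and three. For $\phi=\id+\xi$, the condition
$\det D\phi=1$ and formula (\ref{weber}) become
\begin{equation}\label{cauchy}
\xi-\PP\xi=G(\xi),\qquad \PP\dot\xi=v_0-B(\xi,\dot\xi).
\end{equation}
For divergence free $g\in Z$ consider the equation
\[
\xi(t)=tg+t\int_0^1B(\xi,\dot\xi)\,ds-\int_0^tB(\xi,\dot\xi)\,ds+G(\xi(t))
\]
in the space of $\xi\in C^1([0,1],Z)$ with $\xi(0)=0$. For small $g$, the
implicit function theorem gives a unique small solution. It depends smoothly
on $g$ and has norm $O(\|g\|_Z)$. It satisfies (\ref{cauchy}) with
$v_0=g+\int_0^1B(\xi,\dot\xi)\,ds$.

Take $g=\PP(h-\id)$. Both $\xi(1)$ and $h-\id$ are small solutions of
$u=g+G(u)$. Since $G$ is a contraction near $0$, they are equal. The maps
$\phi_t$ are $C^1$-close to the identity, so they are diffeomorphisms.

For smoothness we use the argument of Ebin and Marsden [1970]. The map
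$g\mapsto\xi$ is smooth and commutes with translations, and the translates of
$g$ depend smoothly on the translation vector. Thus all spatial derivatives
of $\xi$ lie in $C^1([0,1],Z)$. Smoothness in $t$ follows by induction from
$v=\PP(\pi\circ\phi^{-1})$ and $\pi=(D\phi)^{-T}v_0$.

Finally, for small $g$ we have $|D\phi\,\dot y|\ge\frac12|\dot y|$ and
$\|\omega_0\|_\infty\le\frac14$. Then (\ref{exc}) and (\ref{loop}) give
$\A(\psi)-\A(\phi)\ge\frac1{16}\iint|\dot y|^2$. The right side vanishes only
if $\psi=\phi$. \qed

This proves the first half of Corollary \ref{besov}. The second half follows
from Theorem \ref{main}(b) and (\ref{lp}), on taking $m(r)=1/\log(1/r)$ for
small $r$.

\section{Planar Flows and the Third Dimension}\label{redsec}
From now on $m$ is a modulus with $\int_0^1m(r)\,dr/r=\infty$. For a smooth
planar extremal $\phi$, and a smooth loop $\gamma:[0,1]\to\R^2$ with
$\gamma(0)=\gamma(1)=0$, we put
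\[
\I_X(\gamma)=\int_0^1\Big(|D\phi_t(X)\dot\gamma|^2
+\omega_0(X)\,\gamma\wedge\dot\gamma\Big)dt ,
\]
where $a\wedge b=a_1b_2-a_2b_1$. Preston [2006] used this index form along a
particle path to detect conjugate points in three dimensions.

\begin{prop}\label{planar}
For every $\epsilon\in(0,\frac12)$ there is a smooth extremal $\phi$ on
$\T^2$, with $\A(\phi)<\frac18$, such that:

{\rm(i)} $\|\phi_1-\id\|_m<\epsilon$;

{\rm(ii)} $\phi$ minimizes $\A$ among motions of $\T^2$ ending at $\phi_1$;

{\rm(iii)} $\I_0(\gamma)<0$ for some $\gamma$.
\end{prop}

\noindent\textbf{Proof of Theorem \ref{main}(b), given Proposition
\ref{planar}\quad}
Write points of $\T^3$ as $(X,X_3)$. Let $\Phi_t=(\phi_t(X),X_3)$ and
$h=\Phi_1$. Then $\Phi$ is an extremal and $\|h-\id\|_m<\epsilon$.

We first show that some smooth motion ending at $h$ has action less than
$\A(\phi)$. Choose a smooth $b\not\equiv0$ supported in the open set where
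$\I_X(\gamma)<0$. For an integer $n$, the field
\[
\xi_t=\Big(b(X)\gamma(t)\cos2\pi nX_3,\;
-\frac{\nabla b(X)\cdot\gamma(t)}{2\pi n}\sin2\pi nX_3\Big)
\]
is divergence free and vanishes for $t=0,1$. For each $t$ let $y_t$ be its
time-$\tau$ map, and let $\psi_t=\Phi_t\circ y_t$. Taylor expansion of
(\ref{exc}) gives
\[
\A(\psi)-\A(\Phi)=\frac{\tau^2}4\Big(\int_{\T^2}b^2\,\I_X(\gamma)\,dX
+O(n^{-2})\Big)+O(\tau^3).
\]
This is negative if we take $n$ large and then $\tau$ small.

Now suppose that $\psi$ is a minimizer in either of the two classes. Then
$\A(\psi)<\A(\phi)<\frac18$, so the lift of $\psi$ ends at $h$. Following
Shnirelman, we rescale the vertical direction. With
$L=\operatorname{diag}(1,1,2)$, the maps $L^{-1}\circ\psi_t\circ L$ form a
motion in the same class, which again ends at $h$. The horizontal part of the
action is unchanged and the vertical part is divided by four. The vertical
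part must therefore vanish.

By continuity, $\psi_t$ then preserves each plane $X_3=\mbox{const}$. It
preserves area in almost every such plane by Fubini's theorem, and so in all
of them by continuity. In almost every plane we obtain a planar motion ending
at $\phi_1$. By (ii) we get $\A(\psi)\ge\A(\phi)$, which is a
contradiction. \qed

\section{Controlling the Deformation at a Point}\label{ctrlsec}
In this section we study the auxiliary control problem. We identify $\R^2$
with $\C$ and fix $\Omega>0$. At a stagnation point with vorticity $\Omega$,
the velocity gradient is
\[
A_\sigma z=\frac{i\Omega}2z+\sigma\bar z ,
\]
where $\sigma=\partial_{\bar z}v$ is the strain. A \emph{history} is an
element $\sigma$ of the real Banach space $H=C([0,1],\C)$. Its deformation
$F_\sigma(t)\in\operatorname{SL}(2,\R)$ solves $\dot F=A_\sigma F$ with
$F(0)=I$. We set
\[
\I_\sigma(\gamma)=\int_0^1\big(|F_\sigma\dot\gamma|^2
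+\Omega\,\gamma\wedge\dot\gamma\big)dt .
\]

Write $F_\sigma z=\alpha(z+\kappa\bar z)$, so that
$|\alpha|^2(1-|\kappa|^2)=1$. The equation for $F$ becomes
\[
\dot\kappa=\frac{\sigma}{\alpha^2},\qquad
\frac{\dot\alpha}{\alpha}=\frac{i\Omega}2+|\alpha|^2\bar\kappa\dot\kappa .
\]
In terms of $\zeta=\zeta_1+i\zeta_2=|\alpha|\kappa$ we obtain
\begin{equation}\label{zeta}
F_\sigma z=e^{i\chi}\big(\sqrt{1+|\zeta|^2}\,z+\zeta\bar z\big),\qquad
\dot\chi=\frac\Omega2+\zeta\wedge\dot\zeta,\quad\chi(0)=0 .
\end{equation}
Conversely, a curve $\zeta$ determines $\kappa$, $\alpha$ and
$\sigma=\alpha^2\dot\kappa$. Thus $\sigma\mapsto\zeta$ is a diffeomorphism of
$H$ onto the space of $C^1$ curves starting at $0$. By (\ref{zeta}), the final
deformation $F_\sigma(1)$ is a smooth function of
\[
\E(\sigma)=\Big(\zeta_1(1),\ \zeta_2(1),\
\int_0^1\zeta_1\dot\zeta_2\,dt\Big)\in\R^3 .
\]
The derivatives of $F_\sigma$ and $\E$ with respect to $\sigma$ are bounded on
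bounded subsets of $H$.

Let $\mathcal O$ be the open set of histories with $\dot\zeta_2>0$ on
$[0,1]$. We fix $\tilde\sigma\in\mathcal O$ and put
$\M=\{\sigma\in\mathcal O:\E(\sigma)=\E(\tilde\sigma)\}$.

\begin{lemma}\label{fibre}
The map $\E$ is a submersion on $\mathcal O$, and the manifold $\M$ is
connected. There are $\sigma\in\M$ and a loop $\gamma$ with
$\I_\sigma(\gamma)<0$.
\end{lemma}

\proof We work with the curves $\zeta$. The variations $t$, $it$ and $t(1-t)$
have independent images under $D\E$, since $\int t(1-t)\dot\zeta_2\,dt>0$. To
join two points of $\M$, we interpolate linearly and add the real multiple of
$t(1-t)$ which restores the last component of $\E$.

Let $\gamma$ be a smooth loop which runs clockwise round the unit square,
starting upwards from the origin. It covers one side in each quarter of
$[0,\frac12]$ and is at rest afterwards. Then
$\int\gamma\wedge\dot\gamma\,dt=-2$. If $\zeta=\sinh\lambda$ is real, then
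(\ref{zeta}) gives $|Fz|^2=e^{2\lambda}z_1^2+e^{-2\lambda}z_2^2$. With
$\lambda=R\sin8\pi t$ we find
\[
\I_\sigma(\gamma)=\int_0^{1/2}e^{-2R|\sin8\pi t|}|\dot\gamma|^2dt-2\Omega ,
\]
which is negative for large $R$. It remains negative for
$\zeta=\sinh\lambda+i\delta t$ on $[0,\frac12]$ if $\delta>0$ is small, and it
does not involve $\zeta$ on $(\frac12,1]$. On that interval we continue
$\zeta_2$, with positive derivative, to the required end value. We then
continue $\zeta_1$ so as to meet the other two conditions. \qed

The controls are vorticity profiles. Fix a smooth function $\eta\ge0$,
$\eta\not\equiv0$, with support in $(\frac12,1)$. Let $\mathcal P$ be the real
vector space of finite sums
\[
\varpi(\rho e^{i\vartheta})=\eta(\rho)\operatorname{Re}\sum_{l\ge0}
c_le^{i(2l+2)\vartheta},\qquad c_l\in\C .
\]
These functions are even and have mean zero. By the Biot--Savart law, a
profile which has been deformed by $F_\sigma(t)$ induces at the origin the
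strain
\begin{equation}\label{Sigma}
\big(\Sigma(\sigma)\varpi\big)(t)=-\frac{i}{2\pi}\int_{\R^2}
\frac{\varpi(y)}{\big(\overline{F_\sigma(t)y}\big)^2}\,dy .
\end{equation}
Expanding $(y+\kappa\bar y)^{-2}$ in powers of $\kappa$, we see that the
complex conjugate of (\ref{Sigma}) is a nonzero constant times
\[
\alpha(t)^{-2}\sum_l(l+1)c_l\,(-\kappa(t))^l .
\]
If $\sigma\in\mathcal O$, then $\zeta$ is injective, and so $\kappa$ traces a
Jordan arc. By Mergelyan's theorem (Rudin [1987]), every continuous function
on a Jordan arc is a uniform limit of polynomials. Hence
\begin{equation}\label{dense}
\Sigma(\sigma)\mathcal P\mbox{ is dense in }H\mbox{ for every }
\sigma\in\mathcal O .
\end{equation}

A \emph{feedback} is a Lipschitz map $U$, with bounded support, from $H$ into
a finite-dimensional subspace of $\mathcal P$, such that
\begin{equation}\label{tangent}
D\E(\sigma)\,\Sigma(\sigma)U(\sigma)=0\qquad\mbox{for all }\sigma\in H .
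\end{equation}
The vector field $\Sigma U$ on $H$ is bounded and Lipschitz, and its flow
preserves $\E$.

\begin{lemma}\label{steer}
There are $S>0$, a piecewise constant family of feedbacks $U_s$ for
$0\le s\le S$, and a loop $\gamma$ with the following property. The solution
of
\begin{equation}\label{ode}
\frac{d\sigma}{ds}=\Sigma(\sigma)U_s(\sigma),\qquad\sigma|_{s=0}=\tilde\sigma ,
\end{equation}
ends at a history $\sigma_*$ with $\I_{\sigma_*}(\gamma)<0$.
\end{lemma}

\proof Let $\mathcal R$ be the closure of the set of end points of all such
solutions. It contains $\tilde\sigma$ and is invariant under the forward flow
of every field $\Sigma U$. By Lemma \ref{fibre} it suffices to show that
$\mathcal R\cap\M$ is open in $\M$, for then $\M\subset\mathcal R$.

At any $p\in\M$, the vectors $\Sigma(p)U(p)$ are dense in the tangent space
$\ker D\E(p)$. Indeed, by (\ref{dense}) there are profiles
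$\varpi_1,\varpi_2,\varpi_3$ whose images under $D\E\,\Sigma$ form a basis of
$\R^3$ at $p$, and hence near $p$. For any $\varpi\in\mathcal P$, condition
(\ref{tangent}) determines smooth coefficients in
$U(\sigma)=\varpi-\sum\lambda_i(\sigma)\varpi_i$ near $p$. Multiplying by a
Lipschitz cutoff gives a feedback. As $\Sigma(p)\varpi$ approaches a given
tangent vector, the numbers $\lambda_i(p)$ tend to zero. This proves the
density.

We conclude by the usual application of Ekeland's principle. Take
$p_0\in\mathcal R\cap\M$, and use a chart to identify a neighborhood of $p_0$
in $\M$ with a closed ball of radius $3\rho$ about $p_0$. Suppose that
$p'\notin\mathcal R$ and $\|p'-p_0\|<\rho$. By Ekeland [1974], there is a
point $p$ of $\mathcal R$ in the ball with $\delta=\|p-p'\|<\rho$ and
\[
\|q-p'\|\ge\delta-\tfrac14\|q-p\|
\]
for all $q\in\mathcal R$ in the ball. The point $p$ is interior, and
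$\delta>0$. Choose a field $\Sigma U$ whose value at $p$ is within $\delta/4$
of $p'-p$, and let $q$ be the image of $p$ under its flow for a small time
$s>0$. The left side above is at most $\delta-\frac34s\delta+o(s)$. The right
side is at least $\delta-\frac5{16}s\delta-o(s)$. This is a
contradiction. \qed

\section{Extremals with Many Scales}\label{scalesec}
We now prove Proposition \ref{planar} by realizing (\ref{ode}) in an exact
solution of the Euler equations. The parameter $s$ will advance as the length
scale decreases. We use the global existence of smooth planar solutions, their
continuous dependence on the data, and the standard potential estimates for
the Biot--Savart law (Majda and Bertozzi [2002]). All velocities have mean
zero. For a point $X$ of the torus, $|X|$ denotes its distance from $0$.
Matrices carry the operator norm, so that $|F^{-1}|=|F|$ when $\det F=1$.

\medskip\noindent\textbf{The background flow.}
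Let $\rho_0=\frac1{10}$. Fix a smooth, odd, periodic, divergence free field
$w$ with $w(z)=\frac i2z+i\bar z$ for $|z|\le2\rho_0$. Let $\tilde\phi$ be the
extremal with initial velocity $\tilde v_0=\Omega w$. Its initial vorticity
$\tilde\omega_0$ equals $\Omega$ on $|X|\le2\rho_0$. Let $\tilde\sigma$ be its
strain at the origin.

By the scaling of time in the Euler equations,
$\tilde\phi_t-\id=O(\Omega)$ in $C^2$ and
$\tilde\sigma=i\Omega+O(\Omega^2)$. Therefore
$\dot\zeta=i\Omega+O(\Omega^2)$. We fix $\Omega>0$ so small that
$\tilde\sigma\in\mathcal O$ and
\begin{equation}\label{bg}
\|\tilde\phi_1-\id\|_m<\frac\epsilon2,\quad |D\tilde\phi_t|\le\frac32,\quad
\A(\tilde\phi)<\frac18,\quad\|\tilde\omega_0-\Omega\|_\infty\le\frac1{64}.
\end{equation}
We then fix $S$, $U_s$ and $\gamma$ as in Lemma \ref{steer}. The feedbacks
take their values in a closed ball $\mathcal K$ of a finite-dimensional
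subspace of $\mathcal P$. The constants below may depend on all these choices
and on $m$. They do not depend on the parameters $\theta$, $N$, $\varpi_n$
that we introduce next.

\medskip\noindent\textbf{The scales.}
The function $m(r)/r$ is continuous and nonincreasing. It tends to infinity as
$r\to0$, since the Dini condition fails. For large $n$ choose $r_n$ with
$m(r_n)=4^nr_n$. Then $r_{n+1}<r_n$, and the monotonicity of $m$ gives
$r_{n+1}\le r_n/4$. Moreover
\[
\int_{r_{n+1}}^{r_n}\frac{m(r)}r\,dr\le4^{n+1}r_n=4m(r_n),
\]
so that $\sum m(r_n)=\infty$.

Let $0<\theta<1$ and let $N$ be large. Put $\mu_n=\theta m(r_n)$ and
$s_n=\sum_{N\le j<n}\mu_j$. Let $N'$ be the last index with $s_{N'+1}\le S$;
then $S-s_{N'+1}\le\mu_N$. Sums over scales will run over $N\le n\le N'$.
Summing geometric series, we have for $0<\rho\le1$
\begin{equation}\label{sums}
\sum_{r_n>\rho}\mu_n\frac{\rho}{r_n}+\sum_{r_n\le\rho}\mu_n\frac{r_n^2}{\rho^2}
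\le C\theta m(\rho).
\end{equation}
We write $e(\rho)=\rho+\theta m(\rho)$, which is again a modulus.

Given profiles $\varpi_n\in\mathcal K$, let $\phi$ be the extremal with
initial vorticity
\begin{equation}\label{data}
\omega_0(X)=\tilde\omega_0(X)+\sum_{n=N}^{N'}\mu_n\varpi_n(X/r_n),
\qquad X\in[-\tfrac12,\tfrac12]^2 .
\end{equation}
This function is smooth and even, so $\phi_t(0)=0$. The terms of the sum have
disjoint supports, so $\|\omega_0-\tilde\omega_0\|_\infty\le C\mu_N$.

We transport each term of (\ref{data}) by $\phi_t$ and call the results
$\omega^b$ and $\omega^n$. The corresponding velocities $v^b$ and $v^n$ are
odd, and $v=v^b+\sum v^n$. Define
\[
\sigma_n(t)=\partial_{\bar z}\Big(v^b+\sum_{N\le j<n}v^j\Big)(t,0),\qquad
F_n=F_{\sigma_n}\qquad(N\le n\le N'+1).
\]
The gradient at $0$ of the field in brackets is $A_{\sigma_n}$, since its curl
there is $\Omega$. Finally, let $n(X)$ be $N$ plus the number of indices
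$j\in[N,N']$ with $r_j>|X|$.

\begin{lemma}\label{est}
There are constants $\Lambda$ and $C$ such that, for large $N$ and all
$t\in[0,1]$, we have $|D\phi_t|\le\Lambda$, $\|\sigma_n\|\le C$, and
\begin{gather}
|D^2\phi_t(X)|\le C\,e(|X|)/|X|,\label{second}\\
|D\phi_t(X)-F_{n(X)}(t)|\le C\,e(|X|),\label{first}\\
\|\sigma_{n+1}-\sigma_n-\mu_n\Sigma(\sigma_n)\varpi_n\|\le C\mu_ne(r_n).
\label{step}
\end{gather}
\end{lemma}

\proof If a vorticity $f$ is supported in a disc of radius $R$, its velocity
$u$ satisfies
\[
\|Du\|_\infty\le C\big(1+\log(R/\ell)\big)\|f\|_\infty
+C\ell\|\nabla f\|_\infty\qquad(0<\ell\le R).
\]
Let $\Lambda(t)=\max_{t'\le t}\|D\phi_{t'}\|_\infty$. We apply the estimate to
$\omega^n$ with $R=\Lambda(t)r_n$ and $\ell=r_n/\Lambda(t)$. We apply it to
$\omega^b$ with $R=1$ and $\ell=1/\Lambda(t)$. Since $\sum\mu_n\le S$, we
obtain
\[
\log\Lambda(t)\le\int_0^t\|Dv\|_\infty dt'
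\le C\int_0^t\big(1+\log\Lambda(t')\big)dt' .
\]
Gronwall's inequality bounds $\Lambda(t)$ by a constant $\Lambda$. It follows
that $\|Dv^n\|_\infty\le C\mu_n$, that $\|\sigma_n\|\le C$, and that
$|\phi_t(X)|$ is comparable to $|X|$.

We take $N$ so large that $\Lambda r_N<\frac1{10}$. The rescaled vorticities
$\mu_n^{-1}\omega^n(t,r_n\,\cdot\,)$ are bounded in $C^1$ and are supported in
a fixed annulus. For $|x-x'|\le|x|/2$ we therefore have
\[
|Dv^n(x)-Dv^n(x')|\le C\mu_n\big(|x-x'|/|x|\big)^{1/2}.
\]
This follows from the Schauder estimate when $|x|\le4\Lambda r_n$, and from
the decay of the Biot--Savart kernel otherwise. Also $v^b$ is bounded in
$C^{1,1/2}$. We sum over $n$ and apply Gronwall's inequality to
$\partial_tD\phi=Dv(\phi)D\phi$. This gives
\[
|D\phi_t(X)-D\phi_t(X')|\le C\big(|X-X'|/|X|\big)^{1/2}
\qquad\mbox{for }|X-X'|\le|X|/(2\Lambda^2).
\]
Hence the rescaled vorticities are bounded in $C^{1,1/2}$. So is $\omega^b$,
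because $\tilde\omega_0$ is constant near $0$. A second use of the Schauder
estimate and the kernel decay yields $\|v^b\|_{C^2}\le C$ and
\begin{equation}\label{pieces}
|D^lv^n(x)|\le C\mu_nr_n^{1-l}\min\{1,r_n/|x|\}^{1+l},\qquad l=0,1,2 .
\end{equation}
Together with (\ref{sums}) this gives $|D^2v(x)|\le Ce(|x|)/|x|$.
Differentiating the equation for $D\phi$ and using Gronwall's inequality, we
obtain (\ref{second}).

Next let $X$ lie in the unit cell, and put $\rho=|X|$, $n=n(X)$ and
$x=\phi_t(X)$. We expand $v^b$, and the $v^j$ with $r_j>\rho$, by Taylor's
formula at $0$. The remaining $v^j$ are bounded directly by (\ref{pieces}).
By (\ref{sums}),
\[
|Dv(x)-A_{\sigma_n}|\le Ce(\rho),\qquad
|v(x)-A_{\sigma_n}x|\le C\rho\,e(\rho).
\]
Gronwall's inequality gives (\ref{first}), and also
\begin{equation}\label{zeroth}
|\phi_t(X)-F_{n(X)}(t)X|\le C|X|\,e(|X|).
\end{equation}

Near the origin the periodic and planar Biot--Savart kernels differ by a
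smooth function. Thus
\[
\sigma_{n+1}(t)-\sigma_n(t)=-\frac{i\mu_n}{2\pi}\int
\frac{\varpi_n(y)}{\big(\overline{\phi_t(r_ny)}/r_n\big)^2}\,dy
+O(\mu_nr_n^2).
\]
On the support of $\varpi_n$ we have $n(r_ny)=n+1$. Also
$F_{n+1}-F_n=O(\mu_n)$ and $\mu_n\le e(r_n)$. So (\ref{zeroth}) gives
$\phi_t(r_ny)/r_n=F_n(t)y+O(e(r_n))$. Both $\phi_t(r_ny)/r_n$ and $F_n(t)y$
are bounded away from zero, and comparison with (\ref{Sigma}) proves
(\ref{step}). \qed

\noindent\textbf{Choice of the profiles.}
The histories $\sigma_n$ depend continuously on the finitely many profiles.
Hence $(\varpi_n)\mapsto(U_{s_n}(\sigma_n))$ is a continuous map of
$\mathcal K^{N'-N+1}$ into itself. By Brouwer's theorem we may choose the
profiles so that
\begin{equation}\label{fix}
\varpi_n=U_{s_n}(\sigma_n)\qquad(N\le n\le N').
\end{equation}

We now let $N\to\infty$ with $\theta$ fixed. Then
$\omega_0\to\tilde\omega_0$ uniformly. The energy estimate shows that $v$
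tends to the background velocity in $L^2$, uniformly in $t$. The velocities
are uniformly Lipschitz, so this convergence is uniform, and
$\phi\to\tilde\phi$ uniformly. Thus $\omega^b$ tends uniformly to the
background vorticity. Since $v^b$ is bounded in $C^2$, we get
$\sigma_N\to\tilde\sigma$. By (\ref{second}) and interpolation,
$D\phi_t\to D\tilde\phi_t$ uniformly in $t$ and in $|X|\ge\rho_0$. Finally,
$\A(\phi)\to\A(\tilde\phi)<\frac18$.

It remains to verify the three properties in Proposition \ref{planar}.

\medskip\noindent\textbf{Proof of (iii)\quad}
By (\ref{step}) and (\ref{fix}), the $\sigma_n$ form an Euler polygon for
(\ref{ode}). Its steps are $\mu_n\le\mu_N$, and its additional errors have sum
at most $CSe(r_N)$. The vector field is bounded, is Lipschitz in $\sigma$, and
switches finitely many times. Therefore $\sigma_{N'+1}\to\sigma_*$. Since
$D\phi_t(0)=F_{N'+1}(t)$ and $\omega_0(0)=\Omega$, we have
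$\I_0(\gamma)\to\I_{\sigma_*}(\gamma)<0$. \qed

\noindent\textbf{Proof of (i)\quad}
By (\ref{tangent}), (\ref{step}) and (\ref{fix}),
\[
|\E(\sigma_{n+1})-\E(\sigma_n)|\le C\mu_ne(r_n).
\]
Summing, and using $\sum\mu_n\le S$, we find
$|F_{n'}(1)-F_n(1)|\le Ce(r_n)$ for $n'>n$.

Let $|X'|\le|X|$. Either $n(X')=n(X)$, or else $n(X')>n(X)$ and
$r_{n(X)}\le|X|$. In both cases (\ref{first}) gives
$|D\phi_1(X)-D\phi_1(X')|\le Ce(|X|)$. Let $\delta$ be the distance from $X$
to $X'$. If $\delta\ge|X|/2$ we use the bound just obtained. If
$\delta<|X|/2$ we use (\ref{second}) and the fact that $e(\rho)/\rho$ is
nonincreasing. In either case
\[
|D\phi_1(X)-D\phi_1(X')|\le C\big(\delta+\theta m(\delta)\big).
\]
So the derivatives $D\phi_1$ are equicontinuous, and
$\phi_1\to\tilde\phi_1$ in $C^1$.

To estimate $\|\phi_1-\tilde\phi_1\|_m$, we use the last inequality for
$\delta\le\delta_0$ and the $C^1$ convergence for $\delta\ge\delta_0$. We get
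\[
\limsup_{N\to\infty}\|\phi_1-\tilde\phi_1\|_m
\le C\theta+C\delta_0/m(\delta_0)
\]
for every $\delta_0>0$. The last term tends to zero with $\delta_0$, and $C$
does not depend on $\theta$. We fix $\theta$ with $C\theta<\epsilon/2$. Then
(i) follows from (\ref{bg}) for large $N$. \qed

\noindent\textbf{Proof of (ii)\quad}
Take $N$ so large that
\begin{equation}\label{last}
\Lambda^2\|\omega_0-\tilde\omega_0\|_\infty\le\tfrac14,\qquad
|D\phi_t(X)|\le2\quad\mbox{for }|X|\ge\rho_0 .
\end{equation}
Let $\psi$ be a planar motion whose lift ends at $\phi_1$, and let
$y_t=\phi_t^{-1}\circ\psi_t$. Note that $\int(\phi_t-\id)=0$ for all $t$.
Subtracting from $\psi_t$ its mean displacement therefore keeps the end point,
and it does not increase the action. So we may assume that
$\int(\psi_t-\id)=0$. Then $\int(y_t-\id)=0$ as well.

We claim that the loops enclose zero area on average:
\begin{equation}\label{calabi}
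\int_{\T^2}\oint y\wedge dy\;dX=0 .
\end{equation}
This expresses the vanishing of the Calabi invariant on a loop of maps. We
prove it with winding numbers, as in Gambaudo and Ghys [1997].

For distinct $X,X'\in\R^2$, consider the winding number of
$y_t(X)-y_t(X')$ about $0$. It is continuous on the connected set of such
pairs, and it is zero for distant pairs. Hence it is always zero. Replacing
$X'$ by its lattice translates, we see that for $X-X'\notin\Z^2$ this loop
winds round no point of $\Z^2$. Let $\Gamma$ be the periodic Green's function,
with $\Delta\Gamma=\sum_{\nu\in\Z^2}\delta_\nu-1$. The form
$(\nabla\Gamma(x)+\frac12x)\wedge dx$ is closed on $\R^2\setminus\Z^2$, so its
integral round the loop vanishes.

We integrate this identity over $X$ and $X'$ in the unit cell. The term with
$\Gamma$ drops out, because $\nabla\Gamma$ is integrable with mean zero and
$y_t$ preserves area. Since $\int\dot y_t\,dX=0$, the remaining term is the
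left side of (\ref{calabi}). This proves the claim.

By (\ref{calabi}) we may replace $v_0$ in (\ref{exc}) by $a_1+a_2$, where
\[
a_1=v_0-\tilde v_0,\qquad a_2(z)=\tilde v_0(z)-\tfrac{i\Omega}2z .
\]
Put $J(X)=\int_0^1|D\phi_t(y_t)\dot y_t|^2dt$. The loop $y(X)$ has length at
most $\Lambda J^{1/2}$. By (\ref{loop}) and (\ref{last}),
$|\oint a_1\cdot dy|\le J/16$.

The field $a_2$ has curl $\tilde\omega_0-\Omega$, so it is a gradient in each
disc of radius $2\rho_0$ about a lattice point. Let $\Pi$ be the identity
outside these discs. Inside each of them, let $\Pi$ be the radial map
$r\mapsto2\max\{r-\rho_0,0\}$. The integrals of $a_2$ round $y$ and round
$\Pi\circ y$ are then equal. The map $\Pi$ is $2$-Lipschitz and is constant on
each disc of radius $\rho_0$. By (\ref{last}), the loop $\Pi\circ y$ has
length at most $4J^{1/2}$. So (\ref{loop}) and (\ref{bg}) give
$|\oint a_2\cdot dy|\le J/16$. Altogether
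\[
\A(\psi)-\A(\phi)\ge\frac38\int_{\T^2}J\,dX\ge0 .
\]
\qed

This completes the proofs of Proposition \ref{planar} and
Theorem \ref{main}.

\section{Conclusions}
We have shown that in a three-dimensional periodic box the optimal control
problem is locally solvable in $C^{1,m}$ precisely when $m$ is a Dini modulus.
The Dini integral measures the total amount of control that the small scales
can supply. When it diverges, a target with very small derivative can conceal
a very large deformation at intermediate times. The slight rotation at the
origin can then be produced more cheaply by using the third dimension.

The construction also has a planar consequence. The horizontal projection of
the competitor in \S\ref{redsec} is a generalized flow on $\T^2$, in the sense
of Brenier [1989], which ends at $\phi_1$ and has action less than
$\A(\phi)$. Thus the classical and generalized minima in two dimensions differ
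for some smooth targets arbitrarily $C^1$-close to the identity.

Some questions remain open. Our counterexamples are products of a planar map
with the identity, and we have not shown that nonexistence persists under
perturbations which break this symmetry. We have not treated domains with
boundary. Finally, the planar factors of our targets do have minimizers, so
the construction does not decide whether the Dini condition is necessary for
existence in two dimensions.

\section{References}
\begin{description}

\item Ambrosio, L. and A. Figalli [2009] Geodesics in the space of
measure-preserving maps and plans, {\it Arch. Ration. Mech. Anal.} {\bf194},
421--462.

\item Arnold, V.I. [1966] Sur la g\'eom\'etrie diff\'erentielle des groupes de
Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides
parfaits, {\it Ann. Inst. Fourier} {\bf16}, 319--361.

\item Bahouri, H. and J.-Y. Chemin [1994] \'Equations de transport relatives
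\`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides,
{\it Arch. Ration. Mech. Anal.} {\bf127}, 159--181.

\item Bahouri, H., J.-Y. Chemin and R. Danchin [2011] {\it Fourier Analysis
and Nonlinear Partial Differential Equations}, Springer-Verlag.

\item Bloch, A.M., P.E. Crouch, D.D. Holm and J.E. Marsden [2000] An optimal
control formulation for inviscid incompressible ideal fluid flow,
{\it Proc. 39th IEEE Conference on Decision and Control};
arXiv:nlin/0103042.

\item Bourgain, J. and D. Li [2015] Strong illposedness of the incompressible
Euler equation in integer $C^m$ spaces, {\it Geom. Funct. Anal.} {\bf25},
1--86.

\item Brenier, Y. [1989] The least action principle and the related concept of
generalized flows for incompressible perfect fluids, {\it J. Amer. Math. Soc.}
{\bf2}, 225--255.

\item Brenier, Y. [1999] Minimal geodesics on groups of volume-preserving maps
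and generalized solutions of the Euler equations, {\it Comm. Pure Appl. Math.}
{\bf52}, 411--452.

\item Drivas, T.D., P. Heslin and G. Misio{\l}ek [2026] Distance geometry and
a hydrodynamical Hopf--Rinow criterion, arXiv:2610.03926.

\item Ebin, D.G. and J.E. Marsden [1970] Groups of diffeomorphisms and the
motion of an incompressible fluid, {\it Ann. Math.} {\bf92}, 102--163.

\item Ekeland, I. [1974] On the variational principle, {\it J. Math. Anal.
Appl.} {\bf47}, 324--353.

\item Elgindi, T.M. and N. Masmoudi [2020] $L^\infty$ ill-posedness for a
class of equations arising in hydrodynamics, {\it Arch. Ration. Mech. Anal.}
{\bf235}, 1979--2025.

\item Gambaudo, J.-M. and \'E. Ghys [1997] Enlacements asymptotiques,
{\it Topology} {\bf36}, 1355--1379.

\item Gay-Balmaz, F. and T.S. Ratiu [2011] Clebsch optimal control formulation
in mechanics, {\it J. Geom. Mech.} {\bf3}, 41--79.

\item Holm, D.D. [2009] Euler's fluid equations: optimal control vs
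optimization, {\it Phys. Lett. A} {\bf373}, 4354--4359.

\item Kiselev, A. and V. \v{S}ver\'ak [2014] Small scale creation for
solutions of the incompressible two-dimensional Euler equation,
{\it Ann. Math.} {\bf180}, 1205--1220.

\item Majda, A.J. and A.L. Bertozzi [2002] {\it Vorticity and Incompressible
Flow}, Cambridge University Press.

\item Pak, H.C. and Y.J. Park [2004] Existence of solution for the Euler
equations in a critical Besov space $B^1_{\infty,1}(\R^n)$, {\it Comm. Partial
Differential Equations} {\bf29}, 1149--1166.

\item Preston, S.C. [2006] On the volumorphism group, the first conjugate
point is always the hardest, {\it Comm. Math. Phys.} {\bf267}, 493--513.

\item Rudin, W. [1987] {\it Real and Complex Analysis}, 3rd ed., McGraw-Hill.

\item Shnirelman, A.I. [1985] The geometry of the group of diffeomorphisms and
the dynamics of an ideal incompressible fluid, {\it Mat. Sb.} {\bf128},
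82--109.

\item Zheligovsky, V. and U. Frisch [2014] Time-analyticity of Lagrangian
particle trajectories in ideal fluid flow, {\it J. Fluid Mech.} {\bf749},
404--430.

\end{description}
\end{document}
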